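\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\A}{\mathcal A}
\newcommand{\II}{\mathrm{II}}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Nielsen equivalence in random 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $k$ we classify, up to Nielsen equivalence, the generating $k$-tuples of the fundamental group of a random Heegaard splitting of genus $g\ge 2$. In particular, for every $g\ge 2$ there is a closed hyperbolic 3-manifold whose fundamental group has two generating $g$-tuples that remain inequivalent after $g-1$ stabilizations.
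\end{abstract}

\maketitle

\section*{Introduction}

A generating $k$-tuple of a group $G$ is the same thing as an epimorphism $F_k\to G$. Two such tuples are \emph{Nielsen equivalent} if the epimorphisms differ by an automorphism of $F_k$. By Nielsen's work this happens exactly when one can pass from one tuple to the other by permuting entries, inverting entries and multiplying one entry by another. He also showed that any two generating $k$-tuples of a free group are equivalent.

To \emph{stabilize} a tuple is to append the identity element to it. Any two generating $g$-tuples $a,b$ become equivalent after $g$ stabilizations, since both become equivalent to $(a,b)$. Kapovich and Weidmann \cite{KW} proved that $g-1$ stabilizations do not suffice in general. Their examples are small cancellation groups, given by random presentations designed for this purpose.

Much of the interest in Nielsen equivalence comes from 3-manifolds. Let $M=V\cup_\Sigma W$ be a Heegaard splitting of genus $g$ and put $G=\pi_1M$. Bases of the free groups $\pi_1V$ and $\pi_1W$ map to generating tuples $(a_1,\dots,a_g)$ and $(b_1,\dots,b_g)$ of $G$, and stabilizing the splitting stabilizes the tuples. The goal of this paper is to show that the phenomenon found in \cite{KW} is the typical behaviour of these tuples, and to find all the other generating tuples of $G$ of a given size.

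We use the model of Dunfield and Thurston \cite{DT}. Fix a symmetric probability measure on the mapping class group of $\Sigma$ whose support is a finite generating set, and glue two copies of a handlebody by the $n$-th step of the associated random walk. A property holds for a \emph{random Heegaard splitting} if its probability tends to $1$ as $n\to\infty$.

\begin{theor}\label{thm:A}
Let $g\ge2$. For a random Heegaard splitting of genus $g$ the manifold $M$ is hyperbolic, and the $(2g-1)$-tuples
\[
(a_1,\dots,a_g,\underbrace{1,\dots,1}_{g-1})\quad\text{and}\quad(b_1,\dots,b_g,\underbrace{1,\dots,1}_{g-1})
\]
are not Nielsen equivalent in $\pi_1M$.
\end{theor}

This is part of a complete classification. Call a subgroup of $\pi_1V$ or of $\pi_1W$ \emph{full} if it has finite index and maps onto $G$. A full subgroup of index $d$ is free of rank $d(g-1)+1$. Our main result is:

\begin{theor}\label{thm:B}
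Let $g\ge 2$ and $k\ge1$. For a random Heegaard splitting of genus $g$, every generating $k$-tuple of $\pi_1M$ is Nielsen equivalent to one of the following:
\begin{enumerate}
\item $(a_1,\dots,a_g,1,\dots,1)$ or $(b_1,\dots,b_g,1,\dots,1)$;
\item the image of a basis of a proper full subgroup of rank $k$.
\end{enumerate}
The two tuples in {\rm(1)} are equivalent if and only if $k\ge 2g$. No tuple in {\rm(2)} is equivalent to a tuple in {\rm(1)}. Two tuples in {\rm(2)} are equivalent if and only if the two subgroups lie in the same handlebody group and are conjugate there.
\end{theor}

Thus there are exactly two Nielsen classes for $g\le k\le 2g-2$. For $k=2g-1$ there are $2+2(2^g-2^\beta)$ classes, where $\beta=\dim H^1(M;\mathbb Z/2)$. For $k\ge2g$ there is only one class unless $g-1$ divides $k-1$.

Randomness is used only to guarantee a geometric condition, stated in Definition~\ref{def:wide}. Its main part is that $V$ and $W$ are separated by a long product region. We do not know whether large Hempel distance alone implies the conclusion of Theorem~\ref{thm:B}.

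The corresponding facts about embedded surfaces are known. Hass, Thompson and Thurston \cite{HTT} constructed splittings whose sides can be exchanged by an isotopy only after $g$ stabilizations, and Johnson \cite{J} showed that all splittings of large distance have this property. Scharlemann and Tomova \cite{ST} proved that, when the distance is large, every splitting of bounded genus is a stabilization of the given one. These theorems do not imply their algebraic versions. Nielsen equivalence allows arbitrary homotopies of graphs, and a generating tuple need not come from a Heegaard splitting at all \cite{BZ,Li}.

On the algebraic side, Lustig and Moriah \cite{LM} distinguish minimal generating tuples by torsion invariants. The result closest to Theorem~\ref{thm:B} is due to Namazi and Souto \cite{NS}. For gluings by high powers of a generic pseudo-Anosov map they showed that the rank is $g$ and that every minimal generating tuple comes from one of the two handlebodies. The interplay between rank and long product regions is developed much further by Biringer and Souto \cite{BS}. These works study a graph of minimal length in a given Nielsen class. Our argument, outlined in the next section, follows a geometric object along an arbitrary sequence of Nielsen moves.

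\section{Outline of the proof}

Represent an epimorphism $F_k\to\pi_1M$ by a graph with geodesic edges. Add geodesic triangles and tetrahedra to it, one at a time and without changing its fundamental group, until they cover $M$. We call the resulting complexes \emph{frames}.

In Section~\ref{S:hulls} we enclose each frame in a compact 3-manifold $Y$ immersed in $M$, its \emph{hull}. The hull minimizes boundary area plus volume, and $F_k$ maps onto $\pi_1Y$. By the Gauss--Bonnet formula $\partial Y$ has area $O(k)$. It follows that adding one simplex to the frame adds only $O(k)$ to the volume of the image of $Y$. The construction combines the tower of Papakyriakopoulos \cite{P}, which Meeks and Yau \cite{MY} used together with area minimization, with an obstacle problem in the spirit of shrinkwrapping \cite{CG} and of the minimizing hulls of \cite{HI}.

Suppose that $V$ and $W$ are separated by $N\gg k$ parallel copies of $\Sigma$, called \emph{walls}. Near most walls $\partial Y$ has very little area. In Section~\ref{S:neck} we show that such a wall is either \emph{heavy}, and $Y$ carries a finite index subgroup of its fundamental group, or \emph{light}, and $Y$ crosses it only through tiny gates. As the frame grows there is a moment when about half of the walls are heavy. A light wall then gives a lift of our epimorphism to $\pi_1V*\pi_1W$, and a heavy wall shows that the image of this lift contains a finite index subgroup of a factor. This yields the list in Theorem~\ref{thm:B}.

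If $k<2g$, a count of generators shows that all heavy walls lie on the same side of all light walls. A two-parameter family of frames shows that this side is unchanged by Nielsen moves. Here the guiding picture is that of \cite{HTT}: a sweepout from $V$ to $W$ cannot be deformed into one from $W$ to $V$ without having two fronts at some time. For the tuples in (2) the same family shows that the lift itself is an invariant.

In Section~\ref{S:random} we verify the geometric hypotheses for random splittings, and in Section~\ref{S:proof} we complete the proof.

\section{Preliminaries}

\begin{conv}
In Sections 2--4, $M$ is a complete oriented hyperbolic 3-manifold with positive injectivity radius, $F$ is a free group of rank $k$, and $\rho:F\to\pi_1M$ is an epimorphism.
\end{conv}

\subsection{Conventions regarding manifolds and perimeter}

An \emph{$M$-manifold} is a Riemannian 3-manifold without boundary, usually incomplete, with a local isometry $p$ to $M$. Maps between subsets of $M$-manifolds are required to commute with $p$. A \emph{standard ball} is an open set that $p$ maps isometrically onto an embedded round ball.

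We refer to \cite{Mag} for sets of finite perimeter. We write $|E|$ for volume and $\Per(E)$ for perimeter, and put
\[
\A(E)=\Per(E)+|E|.
\]
The same quantities measured in an open set $O$ are denoted $\Per(E;O)$ and $\A(E;O)$. In every open set we have
\begin{equation}\label{eq:sub}
\A(E\cup E')+\A(E\cap E')\le\A(E)+\A(E').
\end{equation}
If $f$ is a map of $M$-manifolds and $E$ is relatively compact, then
\begin{equation}\label{eq:push}
\Per(f(E);O)\le\Per(E;f^{-1}O).
\end{equation}
Indeed, the right side bounds the variation in $O$ of the multiplicity function $u$ of $f|_E$, and $\min(u,1)$ is the indicator function of $f(E)$.

We use the following regularity theorem \cite[Part III]{Mag}. Suppose that $\Per(E;B)\le\Per(E';B)+\Lambda|E\triangle E'|$ whenever $E\triangle E'$ is compactly contained in a standard ball $B$ of radius $s$. Then, after a change of measure zero, $E$ is a closed submanifold with $C^{1,\alpha}$ boundary. The boundary has weak mean curvature at most $\Lambda$ in absolute value, and hence is locally of class $W^{2,2}$. The volume of $E$ in the $s$-ball about any of its points is bounded below in terms of $\Lambda$ and $s$. For us mean curvature is the sum of the principal curvatures.

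\subsection{Barriers}

\begin{defn}[Barrier]
A \emph{barrier} is a closed set $X$ of locally finite perimeter in an $M$-manifold, with the following property for some $s>0$. Every point of $X$ is the centre of a standard ball $B$ of radius $s$, and $\A(X;B)\le\A(E;B)$ whenever $X\subset E$ and $E\setminus X\Subset B$.
\end{defn}

By \eqref{eq:sub} a barrier satisfies
\begin{equation}\label{eq:cut}
\A(E\cap X;B)\le\A(E;B)\qquad\text{whenever }E\setminus X\Subset B.
\end{equation}
The manifold $M$ is a barrier. The fibre product $X\times_MX'$ of two barriers is a barrier: it is locally their intersection, and we can apply \eqref{eq:cut} twice. If a barrier is a compact $C^1$ submanifold, then each of its covers extends over a collar and is again a barrier.

\subsection{Frames}

\begin{defn}[Frame]
A \emph{frame} is a simply connected simplicial complex $T$ of dimension at most $3$, with a free cocompact action of $F$ having at most $2k$ orbits of vertices, together with a $\rho$-equivariant map from its vertices to $\HH$.
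\end{defn}

We extend the map on vertices to a map $\sigma:T\to\HH$ by straight simplices, which may be degenerate. The quotient $\bar T=T/F$ has fundamental group $F$ and maps to $M$.

An inclusion $T\subset T'$ of frames is a \emph{step} if all simplices of $T'\setminus T$ of dimension at least $2$ are faces of translates of a single simplex. We allow $T=\emptyset$ here. A \emph{filtration} is a sequence of steps $\emptyset\subset T_0\subset\dots\subset T_m$ in which all the $T_i$ have the same vertices.

\begin{lem}\label{lem:filt}
Let $\emptyset\subset T_0$ be a step and let $\Omega$ be a compact subset of the interior of the convex core of $M$. Then $T_0$ begins a filtration whose last term covers $\Omega$. Each later step adds either the orbit of a triangle with at least two edges already present, or the orbit of a tetrahedron with all edges already present.
\end{lem}

\begin{proof}
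Both operations preserve simple connectivity. By shortening an edge path, the first allows us to join any two vertices. So we can add any finite set of simplices. A compact subset of the interior of the convex hull of the limit set lies in the convex hull of finitely many vertices. By Carath\'eodory's theorem it lies in finitely many simplices.
\end{proof}

\begin{conv}\label{conv:eps}
Each argument below involves finitely many frames. After these are chosen we fix $\eps>0$, smaller than the injectivity radius of $M$ and sufficiently small for all of them. For a simplex $\tau$ we denote by $C_\tau\subset\HH$ the closed $\eps$-neighbourhood of $\sigma(\tau)$.
\end{conv}

A \emph{lift} of $T$ to a barrier $X$ is a map $\phi:\bar T\to X$ over $M$ such that for each simplex $\tau$ there is a map $\phi_\tau:C_\tau\to X$ over $M$ with $\phi=\phi_\tau\sigma$ on $\tau$. The compact connected set $K=\bigcup\phi_\tau(C_\tau)$ is the \emph{obstacle} of the lift. Lifts to $X$ and to $X'$ determine a lift to $X\times_MX'$. Since the $C_\tau$ are simply connected, a lift to a manifold $X$ also determines a lift to the cover of $X$ corresponding to $\phi_*(F)$.

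\section{Hulls of frames}\label{S:hulls}

\begin{defn}[Hull]
A \emph{prehull} of a frame $T$ is a barrier $Y$ that is a compact connected $C^1$ submanifold of codimension $0$, together with a lift $\phi$ of $T$ to $Y$, such that
\begin{equation}\label{eq:min}
\A(Y)\le\A(E)\qquad\text{whenever }K\subset E\subset Y.
\end{equation}
A \emph{hull} is a prehull for which $\phi_*:F\to\pi_1Y$ is onto.
\end{defn}

The main purpose of this section is to prove:

\begin{thm}\label{thm:hull}
If $T$ is lifted to a barrier $X$, then there are a hull $Y$ of $T$ and a map $Y\to X$ compatible with the lifts. Every hull satisfies $\Per(Y)\le 51k$.
\end{thm}

\begin{lem}\label{lem:min}
Let $T$ be lifted to a barrier $X$. Then $\A$ attains its minimum among the sets $E$ with $K\subset E\subset X$, and every minimizer $Y$ is a prehull. The surface $\partial Y$ is of class $W^{2,2}$, and its mean curvature is bounded in terms of $\eps$. The surface $\partial Y\setminus K$ is smooth and stable, with constant mean curvature of absolute value $1$.
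\end{lem}

\begin{proof}
A minimizer $Y$ exists by local compactness and lower semicontinuity. Let $B$ be one of the balls in the definition of the barrier $X$. If $Y\subset E$ and $E\setminus Y\Subset B$, then \eqref{eq:cut} gives
\begin{equation}\label{eq:out}
\A(Y)\le\A(E\cap X)\le\A(E).
\end{equation}
Let $B_\eps$ be a standard ball of radius $\eps$ and put $\Lambda=\A(B_\eps)/|B_\eps|$. The isoperimetric inequality gives $\A(E\cap B_\eps)\ge\Lambda|E\cap B_\eps|$ for every $E$. Hence $\A(E\cup B_\eps)\le\A(E)+\Lambda|B_\eps\setminus E|$ by \eqref{eq:sub}. Up to measure zero $K$ is a countable union of such balls. So for $E\subset Y$ we have
\begin{equation}\label{eq:in}
\A(Y)\le\A(E\cup K)\le\A(E)+\Lambda|K\setminus E|.
\end{equation}
Now let $E\triangle Y\Subset B$. Apply \eqref{eq:out} to $Y\cup E$ and \eqref{eq:in} to $Y\cap E$, add, and use \eqref{eq:sub}. We obtain $\A(Y)\le\A(E)+\Lambda|K\setminus E|$, so the regularity theorem applies.

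Since $|Y|<\infty$, the lower volume bound shows that $Y$ is compact. It is connected, as a component missing $K$ could be deleted. It is a barrier by \eqref{eq:out}. Away from $K$ it minimizes $\A$ locally, which gives smoothness and the value of the mean curvature. The second variation of $\A$ is nonnegative for inward variations supported off $K$. It takes the same value on normal speeds $u$ and $|u|$, so $\partial Y\setminus K$ is stable.
\end{proof}

The lemma applies to every prehull, by taking $X=Y$.

\begin{lem}\label{lem:collar}
There is $s_0=s_0(M,\eps)>0$ with the following property. Every prehull $Y$ is a deformation retract of an $M$-manifold $Y^+$ in which each point of $Y$ is the centre of a standard ball of radius $s_0$. Moreover, intrinsic discs in $\partial Y$ of radius $s\le s_0$ have area at least $s^2$.
\end{lem}

\begin{proof}
Let $t$ be small compared with $1$ and with the injectivity radius of $M$. Call $\partial Y$ \emph{$t$-flat at $x$} if $p$ maps a neighbourhood of $x$ in $\partial Y$ homeomorphically onto the graph, in normal coordinates, of a function on the tangent disc of radius $t$ with gradient at most $1/100$.

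Suppose that $\partial Y$ is $t$-flat everywhere. Averaging the outer normal gives a unit vector field $\xi$ along $\partial Y$, close to the normal, with derivative $O(1/t)$. For a universal $c>0$ the map $(x,s)\mapsto\exp(s\xi(x))$ on $\partial Y\times[0,2ct)$ is an immersion that distorts lengths by a factor less than $2$. Attach this collar to $Y$. In the resulting manifold $Y^+$ every point of $Y$ is the centre of a standard ball of radius $ct$. It therefore suffices to find one $t$ that works for all prehulls.

By compactness each prehull has some such $t$. If there is no uniform one, then there are prehulls $Y_j$, points $x_j\in\partial Y_j$ and numbers $t_j\to0$ such that $\partial Y_j$ is $t_j$-flat everywhere but not $2t_j$-flat at $x_j$. Rescale by $1/t_j$. The mean curvatures tend to $0$ uniformly, so elliptic estimates give uniform interior $C^{1,\alpha}$ bounds for the local graphs. A subsequence of the pointed immersions $(\partial Y_j,x_j)$ converges locally in $C^1$ to a complete connected immersed minimal surface $S$ in $\mathbb R^3$. We show that $S$ is a plane, which contradicts the choice of $x_j$. After passing to a subsequence there are two cases.

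\smallskip\noindent{\bf Case 1:} The rescaled intrinsic distance from $x_j$ to the obstacle tends to infinity. By \cite{RST}, a two-sided stable surface of constant mean curvature in a hyperbolic 3-manifold satisfies $|\II|\le C/\min(d,1)$ at distance $d$ from its boundary, with $C$ universal. So $S$ is flat.

\smallskip\noindent{\bf Case 2:} This distance stays bounded. A point of $\partial Y_j$ in the obstacle lies on the boundary of an $\eps$-ball contained in $Y_j$. Inside the standard ball of $Y_j^+$ about that point, $\partial Y_j$ avoids the interior of this $\eps$-ball. Since $\eps/t_j\to\infty$, the surface $S$ lies locally on one side of one of its tangent planes. By the maximum principle and analyticity it is that plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Let $Y_1$ be a minimizer in $X$. If $Y_j$ is not a hull, let $Y_{j+1}$ be a minimizer in the cover of $Y_j$ corresponding to $\phi_*(F)$. Suppose that this never stops. Then for $i<j$ we have a map $f:Y_j\to Y_i$ that is not $\pi_1$-surjective. It preserves the base points given by a vertex of $\bar T$.

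By \eqref{eq:push} and \eqref{eq:min}, $\A(Y_j)$ is at most the sum of the $\A(C_\tau)$ over the simplices of $\bar T$. Put $s=s_0/100$. In the length metric of $Y_j$ choose a maximal $s$-separated set containing the base point. The ball of radius $s/2$ about any point contains either a standard ball or a boundary disc of radius $s/4$. So the size of this set is bounded independently of $j$. In particular all $p(Y_j)$ lie in one compact subset of $M$, in which we fix a finite $s$-dense set of labels. Form a graph on the separated set by joining points at distance at most $3s$, and give each vertex a label within $s$ of its image in $M$. For some $i<j$ the pointed labelled graphs of $Y_i$ and $Y_j$ are isomorphic.

By Lemma~\ref{lem:collar}, every based loop in $Y_i$ is homotopic to a concatenation $\gamma$ of shortest paths between adjacent vertices. Let $\gamma'$ be the corresponding loop in $Y_j$, parametrized so that $p\gamma$ and $p\gamma'$ stay within $8s$ of each other. The loops $\gamma$ and $f\gamma'$ start at the same point. As long as their distance in $Y_i^+$ is less than $s_0$, it equals the distance of their images in $M$. Hence it never exceeds $8s$, and the two loops are homotopic in $Y_i^+$. So $f$ is $\pi_1$-surjective, a contradiction. This proves the first assertion.

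Now let $Y$ be any hull. As $b_1(Y)\le k$, we have $\chi(\partial Y)=2\chi(Y)\ge 2-2k$. The Gauss--Bonnet formula extends by approximation to surfaces of class $C^1\cap W^{2,2}$ and gives
\[
\Per(Y)=-2\pi\chi(\partial Y)+\int_{\partial Y}\det\II\le4\pi(k-1)+\int_{\partial Y}\det\II .
\]
Off $K$ we have $\det\II\le1/4$. At almost every point of $\partial Y\cap K$ the form $\II$ agrees with that of some $\partial C_\tau$, because two $W^{2,2}$ functions have the same second derivatives almost everywhere on the set where they agree.

The parts of $\partial C_\tau$ lying over faces of $\sigma(\tau)$ have bounded area and $\det\II=\tanh^2\eps$. The parts lying over edges have area $O(\eps)$ and $\det\II=1$. The parts lying over vertices are mapped into at most $2k$ spheres of radius $\eps$ in $Y$, and each sphere contributes at most $4\pi\cosh^2\eps$. For small $\eps$ we get $\frac34\Per(Y)\le12\pi k$, and $16\pi<51$.
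\end{proof}

A map $f:Y\to Y'$ of hulls, compatible with the lifts, is \emph{small} if $|Y'\setminus f(Y)|\le70k$.

\begin{lem}\label{lem:small}
Let $Y,Y'$ be hulls of frames $T\subset T'$. There is a hull $Y''$ of $T$ with a small map to $Y$ and a compatible map to $Y'$. If $T\subset T'$ is a step, the second map is small too. If $\emptyset\subset T$ is a step, then $|Y|\le15$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:hull} to $Y\times_MY'$ to obtain $Y''$ and $f:Y''\to Y'$. A geodesic tetrahedron has boundary area at most $4\pi$ and volume less than $2$. So in a step the new part $E$ of the obstacle satisfies $\A(E)\le15$. By \eqref{eq:min} and \eqref{eq:push},
\[
|Y'|\le\A(f(Y'')\cup E)\le|f(Y'')|+51k+15.
\]
The same estimate applies to the trivial step $T\subset T$. The last claim follows from $\A(Y)\le\A(K)$.
\end{proof}

\section{Hulls in a neck}\label{S:neck}

\begin{defn}[Neck]
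Let $\Sigma$ be a closed orientable surface of genus $g\ge2$ and let $0<r\le1$. An \emph{$(N,r)$-neck} is a submanifold $U\cong\Sigma\times[0,1]$ that separates $M$ into a left part $M_-$ and a right part $M_+$, together with level surfaces $Z_1,\dots,Z_N$, called \emph{walls} and numbered from left to right. We require that the injectivity radius be at least $10r$ along each wall, and that the open $10r$-neighbourhoods $U_j$ of the $Z_j$ be disjoint and contained in $U$.
\end{defn}

Throughout this section we fix an $(N,r)$-neck in the interior of the convex core of $M$, and for each $j$ a ball $B_j$ of radius $r$ centred on $Z_j$. Let $Y$ be a hull. We call the wall $j$ \emph{heavy} if $|p(Y)\cap B_j|\ge|B_j|/2$, and \emph{light} otherwise. We call it \emph{good} if $\Per(Y;p^{-1}U_j)\le\eta$, where $\eta$ is given by the next lemma.

\begin{lem}\label{lem:good}
There is $\eta=\eta(r)>0$ such that the following hold for every good wall $j$.
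\begin{enumerate}
\item If $j$ is heavy, then $Y$ contains a connected graph $S_j$ over $U_j$ such that the image of $\pi_1S_j$ in $\pi_1U$ has finite index.
\item If $j$ is light, then $|p(Y)\cap B_j|\le|B_j|/4$. Moreover $Y$ is the union of open sets $Y_-$ and $Y_+$, such that $p(Y_-)\setminus U_j$ lies to the left of $Z_j$ and $p(Y_+)\setminus U_j$ lies to the right of $Z_j$. Each component of $Y_-\cap Y_+$ is mapped into an $r$-ball whose centre is within $4r$ of $Z_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Below, $C$ denotes various constants depending only on $r$. Choose a maximal $r$-separated subset $\{z_a\}$ of $Z_j$ containing the centre of $B_j$. The balls $B(z_a,5r)$ are embedded and overlap with multiplicity at most $C$.

(1) Choose points $x_a\in B(z_a,r)$ independently and uniformly. Join $x_a$ to $x_b$ by the short geodesic whenever $d(z_a,z_b)\le3r$. The resulting connected graph carries $\pi_1U$, since every loop in $Z_j$ can be homotoped into it through the balls $B(z_a,5r)$.

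By Crofton's formula, an edge at $x_a$ meets $p(\partial Y)$ with probability at most $C$ times the area of $\partial Y$ over $B(z_a,5r)$. So the graph meets $p(\partial Y)$ with probability at most $C\eta<1/2$. Its vertex in $B_j$ lies in $p(Y)$ with probability at least $1/2$. Thus for some choice the graph meets $p(Y)$ and misses $p(\partial Y)$. Its preimage in $Y$ is then a nonempty finite cover of it. Let $S_j$ be a component of this preimage.

(2) By \eqref{eq:push} and the relative isoperimetric inequality, for each $z\in Z_j$ either $p(Y)$ or its complement has volume at most $C\eta^{3/2}$ in $B(z,5r)$. The first alternative holds at the centre of $B_j$. Since $Z_j$ is connected, it holds for all $z$.

By the coarea inequality there are balls $D_a$ about $z_a$, of radius between $2r$ and $3r$, such that $\partial D_a$ meets $p(\partial Y)$ in length at most $C\eta$ and meets $p(Y)$ in area at most $C\eta$. Cover $p(\partial Y)\cap\partial D_a$ by finitely many disjoint discs in $\partial D_a$ of total diameter at most $C\eta$. The complement of these discs is connected, misses the frontier of $p(Y)$, and is too large to lie in $p(Y)$. So it misses $p(Y)$.

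Hence $p(Y)\cap\partial D_a$ is covered by finitely many open balls of total diameter at most $C\eta$. Let $O$ be the union of these balls over all $a$. Any $r$-ball meets at most $C$ of the spheres $\partial D_a$, so the components of $O$ have diameter at most $C\eta<r$. Let $L$ be the union of the closed left side of $Z_j$ and the closed balls $D_a$. Its frontier lies in $\bigcup\partial D_a$. We take $Y_-$ and $Y_+$ to be the preimages in $Y$ of $O\cup\operatorname{int}L$ and $O\cup(M\setminus L)$.
\end{proof}

Put $\Pi=\pi_1(M_-\cup U)*\pi_1(U\cup M_+)$. This group maps onto $\pi_1M$. A path connected set $S\subset Y$ whose image misses $U_j$ lies over one side of $Z_j$, so $p$ induces a map from $\pi_1S$ to the corresponding factor of $\Pi$. A \emph{splitting at $j$} is a homomorphism $\alpha:\pi_1Y\to\Pi$ that lifts $p_*$ and agrees on every such $\pi_1S$ with this induced map, up to conjugation.

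\begin{lem}\label{lem:split}
\begin{enumerate}
\item There is a splitting at every good light wall.
\item If $j<i<j'$ are good walls, $j$ and $j'$ are light and $i$ is heavy, then there is a homomorphism $\pi_1Y\to\pi_1U$ that agrees with $p_*$ on $\pi_1S_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The universal covers of $M_-\cup U$ and $U\cup M_+$ induce principal $\Pi$-bundles over $Y_-$ and $Y_+$. Both map to the pullback of the universal cover of $M$. Over each component of $Y_-\cap Y_+$ both are trivial. Since $\Pi\to\pi_1M$ is onto, we can glue them there compatibly with the maps to that pullback. Let $\alpha$ be the holonomy of the glued bundle.

(2) Over the part of $Y$ between the two light walls take the pullback of the universal cover of $U$. Glue it in the same way to trivial bundles over the two outer parts.
\end{proof}

\begin{lem}\label{lem:confine}
Let $i$ be a good heavy wall and $j$ a good light wall. Suppose that the image of $\pi_1S_i$ has finite index in $\pi_1Y$, and let $\gamma$ be a closed geodesic in the interior of $Y$. If $j<i$, then $p(\gamma)$ misses $M_-$. If $i<j$, then $p(\gamma)$ misses $M_+$.
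\end{lem}

\begin{proof}
By symmetry assume $j<i$. In the universal cover of $Y$, call the components of the preimage of $Y_-\cap Y_+$ \emph{gates}. They are the edges of a tree whose vertices are the components of the preimages of $Y_-$ and of $Y_+$. Each gate develops into an $r$-ball of $\HH$.

Let $\tilde\gamma$ be a lift of $\gamma$. Since $S_i\subset Y_+$, some nontrivial deck translation $x$ along $\tilde\gamma$ fixes a vertex $v$ of type $Y_+$. As $p_*(x)$ is loxodromic, $x$ fixes no gate.

Suppose that $q\in\tilde\gamma$ lies over $M_-$. Let $e$ be the first gate on the way from the vertex containing $q$ to $v$. The gates $x^{\pm1}e$ differ from $e$ and have the same distance from $v$. So $e$ separates $q$ from $xq$ and from $x^{-1}q$, and $\tilde\gamma$ meets $e$ both before and after $q$. Since $\tilde\gamma$ develops to a geodesic, $q$ develops into the same $r$-ball as $e$. This is impossible, because that ball lies over $U_j$.
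\end{proof}

Let $h(Y)$ be the number of heavy walls of $Y$. By Theorem~\ref{thm:hull}, Lemma~\ref{lem:small} and Lemma~\ref{lem:good}(2), there is $D=D(r)$ with the following properties:
\begin{itemize}
\item every hull has at most $Dk$ walls that are not good;
\item $h(Y)\le h(Y')\le h(Y)+Dk$ for every small map $Y\to Y'$;
\item $h(Y)\le Dk$ for every hull of the first term of a filtration.
\end{itemize}
For the second property, note that a good light wall of $Y$ can be heavy for $Y'$ only if $p(Y')\setminus p(Y)$ contains a quarter of the volume of $B_j$. It now follows from Lemma~\ref{lem:small} that arbitrary hulls $Y,Y'$ of frames $T\subset T'$ satisfy
\begin{equation}\label{eq:h}
h(Y)\le h(Y')+Dk,\qquad\text{and}\qquad|h(Y)-h(Y')|\le Dk\ \text{ for a step.}
\end{equation}

\begin{conv}
From now on $N\ge100Dk$. A hull is \emph{balanced} if $|h-N/2|\le N/4$, and \emph{central} if $|h-N/2|\le N/10$. Two hulls are \emph{linked} if they are joined by a finite zigzag of small maps between balanced hulls. A filtration is \emph{complete} if its last term covers all the balls $B_j$.
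\end{conv}

A balanced hull has a good heavy wall and a good light wall. If $Y\to Y'$ is a map of balanced hulls, then $p(Y)\subset p(Y')$. Hence some wall is good and heavy for both, and some wall is good and light for both. By \eqref{eq:h}, every complete filtration has a term with a hull satisfying $|h-N/2|\le Dk$. We call such a hull a \emph{middle hull} of the filtration.

\begin{prop}\label{prop:link}
Consider two complete filtrations for $\rho$, each beginning with a tree that has at most $k$ orbits of vertices. For small $\eps$, any central hull of a term of the first is linked to any central hull of a term of the second.
\end{prop}

\begin{proof}
Central hulls of terms of one filtration are linked to each other. Indeed, by \eqref{eq:h} the hulls of the intermediate terms, and the hulls joining them given by Lemma~\ref{lem:small}, satisfy $|h-N/2|\le N/10+2Dk$. So we may speak of complete filtrations being linked.

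\smallskip\noindent{\bf Claim:} Two complete filtrations $(T_i)$ and $(T_j')$ with $T_0=T_0'$ are linked.

\smallskip
The complex $T_i\cap T_j'$ is connected, so $T_i\cup T_j'$ is a frame by van Kampen's theorem. Choose a hull of it, and let $h(i,j)$ be its number of heavy walls. Start at a pair $(i,0)$ with $|h-N/2|\le Dk$. While $i>0$, decrease $i$ by one if $h(i,j)\ge N/2$, and increase $j$ by one otherwise.

Each run of decreases starts with $h\le N/2+Dk$, and each run of increases starts with $h\ge N/2-Dk$. By \eqref{eq:h} we have $|h-N/2|\le2Dk$ throughout. The last value of $j$ is never reached, since there $h=N$. So the walk ends at $i=0$, and Lemma~\ref{lem:small} turns it into the required zigzag. This proves the Claim.

\smallskip
Now consider the two given filtrations. Attach the vertices of each to all terms of the other by pendant edges, equivariantly. This changes every term by a step, so each filtration is linked to its enlargement. We may thus assume that the two initial trees have the same vertex set, with at most $2k$ orbits.

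Two such trees differ by finitely many \emph{slides}. A slide replaces the orbit of an edge $[u,v]$ by that of $[u,w]$, where $[v,w]$ is an edge in another orbit. Indeed, slides bring the quotient graph to a rose with pendant edges at a chosen vertex. They realize the Nielsen moves on the petals, and they allow us to slide each pendant edge around any loop.

Adding the orbit of the triangle $[u,v,w]$ to the tree before the slide or to the tree after it gives the same frame. By Lemma~\ref{lem:filt} the two trees begin complete filtrations that agree from the second term on. These are linked, and the Claim finishes the proof.
\end{proof}

\section{Random Heegaard splittings}\label{S:random}

An element of a free group is \emph{primitive} if it belongs to a basis.

\begin{defn}[Wide splitting]\label{def:wide}
A Heegaard splitting $M=V\cup_\Sigma W$ is \emph{$(N,r)$-wide} if $M$ is hyperbolic and, after an isotopy, a product neighbourhood of $\Sigma$ is an $(N,r)$-neck with $M_-\subset V$ and $M_+\subset W$ that has the following property. The part $M_-$ contains the closed geodesic representing the image of some primitive element of $\pi_1V$, and the same holds for $M_+$ and $\pi_1W$.
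\end{defn}

The purpose of this section is to prove:

\begin{thm}\label{thm:random}
For each $g\ge2$ there is $r>0$ such that, for every $N$, a random Heegaard splitting of genus $g$ is $(N,r)$-wide.
\end{thm}

We first locate primitive geodesics in handlebodies. The next lemma is a uniform relative of primitive stability \cite{Min,JKOL}.

\begin{lem}\label{lem:prim}
Let $M$ be a convex cocompact hyperbolic 3-manifold with an $(N,r)$-neck in the interior of its convex core, where $N\ge100D(r)g$. Suppose that $M_-$ is a handlebody and that $M_-\to M$ is a homotopy equivalence. Then the closed geodesic of every primitive element of $\pi_1M$ misses $M_+$.
\end{lem}

\begin{proof}
Take $F=\pi_1M$ and the Cayley tree of a basis containing the element, with a vertex mapped to its axis. Let $Y$ be a middle hull of a complete filtration beginning with this tree. The geodesic lifts to a closed geodesic in $Y$. The map $\phi_*$ is an isomorphism, since $p_*\phi_*$ is the identity.

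Let $i$ be a good heavy wall and $j$ a good light wall. By excision $H_1(U\cup M_+)=H_1(U)=\mathbb Z^{2g}$. If $j<i$, then a splitting at $j$ gives a homomorphism $F\to\mathbb Z^{2g}$ whose image has finite index. This is impossible, as $F$ has rank $g$. So $i<j$. The image of $\pi_1S_i$ has finite index in $\pi_1M=\pi_1Y$, and Lemma~\ref{lem:confine} applies.
\end{proof}

We build the neck by gluing maximally cusped manifolds and then filling the cusps, as Feller, Sisto and Viaggi do in \cite{FSV}. Besides Thurston's hyperbolization and Dehn filling theorems \cite{Kap,Th}, we use the following facts. Bilipschitz constants refer to lengths of paths.

\begin{enumerate}
\item[(F1)] \cite{HK,BB}, see also \cite[Section 4]{Mgd}. Given $m$, $J>1$ and a small $\eps_0>0$, there is $L$ with the following property. Fill at most $m$ cusps of a finite volume hyperbolic 3-manifold along slopes of normalized length at least $L$. Then the result is hyperbolic, and the complement of the $\eps_0$-thin parts of these cusps has a $J$-bilipschitz embedding in it, isotopic to the inclusion.
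\item[(F2)] There is a universal $R$ with the following property. Let $f$ be a $2$-bilipschitz embedding of the $R$-neighbourhood of a closed geodesic $\gamma$ of one complete hyperbolic 3-manifold into another. Then $f(\gamma)$ is homotopic to a closed geodesic in the image of $f$. This is the local-to-global principle for quasigeodesics together with the Morse lemma.
\item[(F3)] \cite{Mah}. Let $\mathcal D$ be the set of meridians of the handlebody in the curve graph of $\Sigma$, and let $w_n$ be the random walk. Then $d(\mathcal D,w_n\mathcal D)\to\infty$ in probability.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
\noindent{\bf Step 1: a block.} Take two pants decompositions of $\Sigma$ with no common curve, and remove them from the two ends of $\Sigma\times[0,1]$. The resulting pared manifold is acylindrical. So it has a hyperbolic structure $Q_0$ whose boundary consists of totally geodesic thrice-punctured spheres. Fix a level surface in its interior, and $r_0\le1$ such that the balls of radius $40r_0$ centred on this surface are embedded in the interior of $Q_0$.

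Stack many copies of $Q_0$ and its mirror image alternately. Fill the inner cusps by $1/m$-surgeries with respect to the surface framing. The result $Q$ is again $\Sigma\times[0,1]$, with pants decompositions $P$ and $P'$ removed from its ends. Apply the Dehn filling theorem to the double. For large $m$ it shows that $Q$ is hyperbolic with geodesic boundary, and contains almost isometric copies of the neighbourhoods of all the chosen level surfaces.

Put $r=r_0/2$. We may increase $N$, so assume $N\ge100D(r)g$ and $Nr\ge R$. We fix such a $Q$ whose interior contains four consecutive $(N,r_0)$-necks $U^1,\dots,U^4$, numbered from $P$ towards $P'$. The two ends of each are at distance at least $20R$. Choose $\eps_0$ much smaller than the injectivity radius of $Q$ on these necks and than their distance to $\partial Q$. Let $L$ be given by (F1) for $6g$ cusps, $J=1.1$ and this $\eps_0$.

\smallskip\noindent{\bf Step 2: filling.} Write $M_w$ for the splitting with meridian sets $\mathcal D$ and $w\mathcal D$. Let $\delta$ and $\delta'$ be the products of the Dehn twists about the curves of $P$ and of $P'$. Fix mapping classes $u,v$ such that $d(u^{-1}\mathcal D,P)\ge3$ and $d(P,v\mathcal D)\ge3$, and put
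\[
w(s,t)=u\,\delta^s(\delta')^t\delta^s\,v.
\]
The manifold $M_{w(s,t)}$ is obtained from $M_{uv}$ by surgery on copies of $P,P',P$ lying in three successive level surfaces. Let $X$ be the complement of this link. It is the union of $Q$, the mirror image of $Q$, and two pared handlebodies. These handlebodies are acylindrical by the assumption on $u$ and $v$, because an essential annulus in a handlebody is disjoint from a meridian. Thrice-punctured spheres are rigid, so the four pieces glue to a finite volume hyperbolic structure on $X$.

First fill the two copies of $P$ to obtain $X_s$, and then fill $P'$. On each cusp the slope has the form $\mu\pm s\lambda$ or $\mu\pm t\lambda$ for a basis $\mu,\lambda$. Normalize $\lambda=1$ and $\mu=x+iy$ in $\mathbb C$, with $y>0$. The squared normalized length of $\mu+s\lambda$ is
\[
\frac{(x+s)^2+y^2}{y}\ge2|x+s|.
\]
So (F1) applies to the first filling for all but $6g(L^2+1)$ values of $s$. For each remaining $s$ it applies to the second filling for all but $3g(L^2+1)$ values of $t$. These bounds do not depend on $u$ and $v$.

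\smallskip\noindent{\bf Claim:} For all other pairs $(s,t)$ the splitting $M_{w(s,t)}$ is $(N,r)$-wide.

\smallskip
We keep the names $U^i$ for the images of the necks. The neck required in Definition~\ref{def:wide} is $U^3$. Let $V'\subset X_s$ be the handlebody to the left of $U^3$. The $\eps_0$-thin parts of the cusps of $X_s$ miss $V'\cup U^3$, so this set has a $1.1$-bilipschitz embedding in $M_{w(s,t)}$.

By (F2) the thrice-punctured spheres at the level of $P'$ remain essential in $X_s$. So they are isotopic to totally geodesic ones \cite{Ad}. Closed geodesics are dense in these spheres, and $U^4$ is wider than $R$. Hence (F2) also shows that the geodesic spheres miss $V'$. They cut off a pared handlebody $C$ with geodesic boundary such that $V'\subset\operatorname{int}C$ is a homotopy equivalence.

Now open the cusps of $C$, by orbifold filling of high order on its double. This gives a convex cocompact handlebody and a $1.1$-bilipschitz homotopy equivalence embedding $V'$ in the interior of its convex core. Apply Lemma~\ref{lem:prim} there to the neck $U^1$. We find a primitive closed geodesic to the left of $U^2$. Its $R$-neighbourhood lies in $V'$. By (F2) the corresponding geodesic of $M_{w(s,t)}$ lies in $V'$. The same argument in the mirror image of $Q$ gives a primitive geodesic of $W$ to the right of $U^3$. This proves the Claim.

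\smallskip\noindent{\bf Step 3: probability.} Fix $q\ge1$ and let $s,t$ range over $\{2,4,\dots,2q\}$. The elements $\delta^s(\delta')^t\delta^s$ are words of even length in the symmetric support of the walk. So all of them are words of one common length $m$. Hence, for some $c>0$, a block of $m$ steps can be sampled as follows. With probability $c$ the block is \emph{special}, and its product is $\delta^s(\delta')^t\delta^s$ with $(s,t)$ uniformly distributed. Otherwise the product is drawn from the residual distribution.

Consider $\ell$ consecutive blocks starting at time $\lfloor n/2\rfloor$. One of them is special with probability $1-(1-c)^\ell$. Let $u$ and $v$ be the products of the steps before and after the first special block. The pair $(s,t)$ of this block is independent of $(u,v)$.

Up to an additive constant, $d(u^{-1}\mathcal D,P)$ is at least $d(\mathcal D,u\mathcal D)$, and $d(P,v\mathcal D)$ is at least $d(\mathcal D,v\mathcal D)$. Apply (F3) to each of the $\ell$ possible positions of the block. We see that $u$ and $v$ satisfy the assumption of Step 2 with probability tending to $1$. So the upper limit of the probability that $M_{w_n}$ is not $(N,r)$-wide is at most
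\[
9g(L^2+1)/q+(1-c)^\ell.
\]
Let $\ell\to\infty$, and then $q\to\infty$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

Theorems~\ref{thm:A} and~\ref{thm:B} follow from Theorem~\ref{thm:random} and the next result.

\begin{thm}\label{thm:main}
The conclusion of Theorem~\ref{thm:B} holds for every $(N,r)$-wide Heegaard splitting of genus $g\ge2$ with $N\ge100D(r)\max(g,k)$.
\end{thm}

Fix such a splitting. Now $\Pi=\pi_1V*\pi_1W$ is a free group, and $\pi_1U$ maps onto each of the two factors. Let $i$ be a good heavy wall of a hull, and let $\alpha$ be a splitting at a good light wall $j$. By Lemma~\ref{lem:good}(1),
\begin{equation}\label{eq:key}
\begin{gathered}
\alpha(\pi_1S_i)\text{ is conjugate to a finite index subgroup}\\
\text{of }\pi_1V\text{ if }i<j,\text{ and of }\pi_1W\text{ if }j<i.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:list}
Every generating $k$-tuple of $G$ is equivalent to a tuple listed in Theorem~\ref{thm:B}.
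\end{lem}

\begin{proof}
Let $\rho:F\to G$ be the corresponding epimorphism. Take a middle hull of a complete filtration, and $i,j,\alpha$ as above. By symmetry assume $i<j$. Since $\pi_1W$ is free and $\pi_1V\to G$ is onto, there is a retraction $\Pi\to\pi_1V$ commuting with the maps to $G$. Composing it with $\alpha\phi_*$ gives a lift $F\to\pi_1V$ of $\rho$. Its image $H$ is full by \eqref{eq:key}.

By Nielsen's theorem our tuple is equivalent to the image of a basis of $H$ followed by trivial entries. Suppose that there is a trivial entry and that $H\neq\pi_1V$. The other entries generate $G$, so we may replace this entry by the image of any element of $\pi_1V\setminus H$. This replaces $H$ by a full subgroup of smaller index, and hence of smaller rank. Repeating the argument we reach $H=\pi_1V$.
\end{proof}

Call a balanced hull \emph{left-handed} if every good heavy wall lies to the left of every good light wall. Define \emph{right-handed} symmetrically.

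\begin{lem}\label{lem:hand}
If $k<2g$, then every balanced hull is left-handed or right-handed, and linked hulls have the same handedness.
\end{lem}

\begin{proof}
Consider only good walls. Suppose that a light wall lies between two heavy ones. By \eqref{eq:key}, $F$ maps onto a finite index subgroup of $H_1(\Pi)=\mathbb Z^{2g}$. Suppose that a heavy wall lies between two light ones. By Lemma~\ref{lem:split}(2), $F$ maps onto a finite index subgroup of $H_1(U)=\mathbb Z^{2g}$. Both are impossible, which proves the first assertion. The second holds because two balanced hulls joined by a map share a good heavy wall and a good light wall.
\end{proof}

Let $\theta$ be an isomorphism from $F$ onto a finite index subgroup of $\pi_1V$ or of $\pi_1W$. A balanced hull \emph{realizes} $\theta$ if $\alpha\phi_*$ is conjugate in $\Pi$ to $\theta$ for some splitting $\alpha$ at a good light wall.

\begin{lem}\label{lem:theta}
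If $Y$ realizes $\theta$, then $\alpha\phi_*$ is conjugate to $\theta$ for every splitting $\alpha$ at every good light wall. Every hull linked to $Y$ also realizes $\theta$.
\end{lem}

\begin{proof}
Assume $\theta(F)\subset\pi_1V$. Since $\theta$ is injective, $\phi_*$ identifies $F$ with $\pi_1Y$. Let $i$ be a good heavy wall and let $F_i\le F$ be the image of $\pi_1S_i$. By \eqref{eq:key}, the wall $i$ lies to the left of the light wall at which $\theta$ is realized. So $F_i$ has finite index in $F$, and on $\pi_1S_i$ the map $\theta$ is conjugate to the composition $\pi_1S_i\to\pi_1U\to\pi_1V$.

Let $j$ be any good light wall. If $j<i$, then by Lemma~\ref{lem:split}(2) the injective map $\theta|_{F_i}$ factors, up to conjugation, through a map onto a finite index subgroup of $\pi_1U$. This is impossible, since a closed surface group is not free. So $i<j$. Any splitting $\alpha$ at $j$ therefore agrees with $\theta$ on $F_i$ after a conjugation. Every element of $F$ has a nonzero power in $F_i$, and roots in $\Pi$ are unique. So $\alpha$ agrees with $\theta$ on $F$.

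Finally, let $f:Y'\to Y''$ be a small map of balanced hulls. Let $\alpha$ be a splitting of $Y''$ at a wall that is good and light for both. Then $\alpha f_*$ is a splitting of $Y'$ and gives the same map $F\to\Pi$. Hence $Y'$ realizes $\theta$ if and only if $Y''$ does.
\end{proof}

Choose a basis of $\pi_1V$ containing the primitive element of Definition~\ref{def:wide}. Map a vertex of its Cayley tree to the axis of that element. Let $\mathcal T_V$ be a complete filtration for $\pi_1V\to G$ that begins with this tree, given by Lemma~\ref{lem:filt}. Define $\mathcal T_W$ in the same way.

\begin{lem}\label{lem:spine}
A middle hull $Y_V$ of $\mathcal T_V$ is left-handed. It realizes an automorphism $\theta_V$ of $\pi_1V$ that commutes with the map to $G$. The symmetric statement holds for $W$.
\end{lem}

\begin{proof}
Here $F=\pi_1V$. Take $i,j,\alpha$ as in \eqref{eq:key}, and compose $\alpha\phi_*$ with the projection of $\Pi$ to the factor named there. The image is a $g$-generated finite index subgroup of a free group of rank $g\ge2$, so it is the whole factor. Free groups of finite rank are Hopfian, so the composition is an isomorphism. Hence $\phi_*$ is an isomorphism, and the image $F_i$ of $\pi_1S_i$ has finite index in $\pi_1Y_V$.

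The hull $Y_V$ contains a closed geodesic lying over $M_-$. So Lemma~\ref{lem:confine} excludes $j<i$, and $Y_V$ is left-handed.

After a conjugation, $\alpha(F_i)\subset\pi_1V$. Free factors of $\Pi$ are closed under taking roots, so $\alpha\phi_*$ becomes an automorphism of $\pi_1V$. It commutes with the map to $G$ up to an inner automorphism of $G$. We remove the latter by conjugating in $\pi_1V$.
\end{proof}

\begin{proof}[Concluding the proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:list} we may assume $k\ge g$, and it remains to decide which of the listed tuples are equivalent. The two tuples in (1) are equivalent if $k\ge2g$. Conjugate full subgroups give equivalent tuples, because conjugating an epimorphism amounts to composing it with an inner automorphism of $F$.

The listed tuples are represented by finitely many epimorphisms. These are the two stabilized maps $\pi_1V*F_{k-g}\to G$ and $\pi_1W*F_{k-g}\to G$, and the restrictions of $\pi_1V\to G$ and $\pi_1W\to G$ to the proper full subgroups of rank $k$. Each of them inherits a complete filtration from $\mathcal T_V$ or $\mathcal T_W$, as follows.
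\begin{itemize}
\item For a stabilized map, add $k-g$ constant loops to each $\bar T$. This does not change the obstacles, so $Y_V$ or $Y_W$ is still a central hull.
\item For a subgroup of index $d$, restrict the action and divide each step after the first into $d$ steps. There are $d\le k$ orbits of vertices.
\end{itemize}
Whenever two of these epimorphisms differ by an isomorphism of their domains, fix such an isomorphism. Now choose $\eps$ so small that Proposition~\ref{prop:link} applies to all the resulting pairs of filtrations, and then choose $Y_V$ and $Y_W$.

If $k<2g$ and the two tuples in (1) were equivalent, then $Y_V$ and $Y_W$ would be linked. This contradicts Lemmas~\ref{lem:hand} and~\ref{lem:spine}.

Let $H\le\pi_1V$ be a proper full subgroup of rank $k$, and put $F'=\theta_V^{-1}(H)$. This subgroup is also full of rank $k$, and $F'\to G$ represents the tuple given by $H$. Regard the frame of $Y_V$ as a frame for $F'$. By Theorem~\ref{thm:hull} it has a hull $Y_H$ with a map $f:Y_H\to Y_V$. The image of $f$ contains the obstacle, so $|Y_V\setminus f(Y_H)|\le51k$ by \eqref{eq:min}. Hence $Y_H$ is central. Pulling back a splitting at a common good light wall, and using Lemma~\ref{lem:theta} for $Y_V$, we see that $Y_H$ realizes the isomorphism $\theta_V|_{F'}:F'\to H$. The same construction applies to subgroups of $\pi_1W$.

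Suppose that the tuple given by $H$ is equivalent to a tuple in (1). By Proposition~\ref{prop:link} and Lemma~\ref{lem:theta}, the hull $Y_V$ or $Y_W$ of the stabilized map realizes an injective homomorphism. This is impossible, since $k>g$ and $\phi_*$ kills $F_{k-g}$.

Suppose finally that the tuples given by $H$ and $H'$ are equivalent. Then $Y_H$ and $Y_{H'}$ are linked, so $H$ and $H'$ are conjugate in $\Pi$ by Lemma~\ref{lem:theta}. They therefore lie in the same free factor and are conjugate in it.
\end{proof}

\end{document}
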